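\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\dd}{\,\mathrm d}

\title[Density and absence of scarring for nonlocal minimal hypersurfaces]{Density and absence of scarring for nonlocal minimal hypersurfaces in every closed Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be any closed connected Riemannian manifold and let $s\in(0,1)$. We prove that $s$-minimal hypersurfaces of large fractional perimeter fill $M$, at a sharp rate, and that their energy can neither concentrate on a null set nor avoid a set of positive volume. For the min-max hypersurfaces of Caselli, Florit-Simon and Serra, the same holds for the area. This gives, for every metric and in every dimension, a nonlocal counterpart of the generic density theorem of Irie, Marques and Neves, and a quantitative but inexact form of equidistribution. Examples on the round sphere show that exact equidistribution fails for general sequences.
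\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS} has a canonical version on every closed Riemannian manifold, whose critical points are called $s$-minimal hypersurfaces. Caselli, Florit-Simon and Serra \cite{CFS} proved that there are always infinitely many of them, which is the nonlocal form of Yau's conjecture. Moy \cite{Moy} supplied the improvement of flatness theorem needed for their local regularity, and Florit-Simon \cite{Flo} found a Weyl law for their fractional perimeters.

The next question is where these hypersurfaces lie. It is raised in \cite[\S2]{Flo}, where it is observed that the classical proof of density seems hard to adapt, and where it is suggested that nonlocal hypersurfaces may have distribution properties valid for \emph{all} metrics. We show that this is the case. The reason has no classical counterpart, and it applies to every $s$-minimal hypersurface of large fractional perimeter, however it is obtained.

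\subsection{Distribution of classical minimal hypersurfaces}
Let $M$ be closed, of dimension $3\le n\le7$. Irie, Marques and Neves \cite{IMN} showed that for a generic metric the union of all closed minimal hypersurfaces is dense. Marques, Neves and Song \cite{MNS} showed that, again for a generic metric, some sequence of them is equidistributed on average, and they asked whether density and equidistribution hold for all metrics.

Large area alone does not force a minimal hypersurface to spread. Song and Zhou \cite{SZ} proved that, generically, every connected two-sided stable minimal hypersurface $S$ is the limit of a sequence of minimal hypersurfaces of diverging area, normalized to have the mass of $S$. This concentration is called \emph{scarring}.

\subsection{Nonlocal minimal hypersurfaces in a closed manifold}
Throughout the paper, $(M,g)$ is a smooth closed connected manifold of dimension $n\ge2$, and $s\in(0,1)$. We follow the conventions of \cite{Moy}. If $H$ is the heat kernel of $M$, we set
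\[
K(x,y):=\int_0^{\infty}H(t,x,y)\frac{\mathrm dt}{t^{1+s/2}}.
\]
The Gaussian bounds on $H$ give
\begin{equation}\label{eq:K}
K(x,y)\le C\,d(x,y)^{-n-s},\qquad \int_{M\setminus B_r(x)}K(x,y)\dd V(y)\le Cr^{-s}.
\end{equation}

\begin{defi}
The \emph{energy measure} of a measurable set $E\subset M$ is
\[
\mu_E(F):=\int_F\int_M|\chi_E(x)-\chi_E(y)|\,K(x,y)\dd V(y)\dd V(x).
\]
Its total mass is the \emph{fractional perimeter} $\Per_s(E)$. The set $E$ is \emph{$s$-minimal} if $\Per_s(E)<\infty$ and $\frac{\mathrm d}{\mathrm dt}\big|_{t=0}\Per_s(\phi_X^t(E))=0$ for every smooth vector field $X$, where $\phi_X^t$ is the flow of $X$.
\end{defi}

The boundary $\partial E$ consists of the points around which every ball meets both $E$ and $\mathcal CE$ in positive measure. We always assume $\Per_s(E)>0$, so that $\partial E\neq\emptyset$. A stack of parallel sheets with spacing $\ell$ has energy of order $\ell^{-s}$ per unit volume. We therefore call
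\[
\ell_E:=\Per_s(E)^{-1/s}
\]
the \emph{wavelength} of $E$.

We recall the existence result. The fractional Allen--Cahn energy is
\[
\mathcal E_\varepsilon(v)=\frac14\iint_{M\times M}(v(x)-v(y))^2K(x,y)\dd V\dd V+\frac1{4\varepsilon^s}\int_M(1-v^2)^2\dd V .
\]

\begin{thm}[Caselli--Florit-Simon--Serra \cite{CFS}]\label{thm:CFS}
For every integer $p\ge1$ there is an $s$-minimal set $E_p$ with
\[
C^{-1}p^{s/n}\le\Per_s(E_p)\le Cp^{s/n}.
\]
Moreover, $\chi_{E_p}-\chi_{\mathcal CE_p}$ is the $L^1$ limit of critical points $v_j:M\to(-1,1)$ of $\mathcal E_{\varepsilon_j}$, with $\varepsilon_j\to0$, whose Morse indices are at most $p$.
\end{thm}

We use no other property of the sets $E_p$, so our results also apply to their variant in \cite{Flo}.

\subsection{Main results}
Below, $|F|$ is the volume of $F$, $F_t$ is the open $t$-neighborhood of $F$, and $\Per(E;F)$ is the classical perimeter of $E$ in $F$, that is, the area of the hypersurface in $F$. Constants depend only on $(M,g)$ and $s$. The first theorem concerns the whole min-max sequence, for an arbitrary metric.

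\begin{thm}\label{thm:minmax}
There are constants $C$ and $N$ such that the following holds.
\begin{itemize}
\item Every ball of radius $Cp^{-\frac{1-s}{n(n-s)}}$ meets $\partial E_p$.
\item The area satisfies $C^{-1}p^{1/n}\le\Per(E_p)\le Cp^{1/n}$.
\item If $\sigma$ is a weak limit of $\Per(E_p;\cdot)/\Per(E_p)$ along any subsequence, then
\[
C^{-1}|F|^{N}\le\sigma(F)\le C|F|^{1-1/n}\qquad\text{for every Borel set }F\subset M .
\]
\end{itemize}
In particular, $\sigma$ and the volume measure have the same null sets.
\end{thm}

The next two theorems require no regularity and no index bound. They say that the fractional perimeter, a single number, determines how closely an $s$-minimal hypersurface approaches every point, and how its energy is spread at all scales above the wavelength.

\begin{thm}[Density]\label{thm:density}
There are constants $C,\gamma>0$ such that every $s$-minimal set $E$ satisfies
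\begin{equation}\label{eq:hole}
d(x,\partial E)\le C\,\ell_E^{\frac{1-s}{n-s}}\qquad\text{for all }x\in M,
\end{equation}
and, for all $\lambda\ge1$,
\begin{equation}\label{eq:typical}
\Big|\Big\{x\in M:\ \lambda^{-1}\ell_E\le d(x,\partial E)\le\lambda\ell_E\Big\}\Big|\ge|M|-C\lambda^{-\gamma}.
\end{equation}
\end{thm}

\begin{thm}[Absence of scarring]\label{thm:energy}
There are constants $C$ and $N$ such that, for every $s$-minimal set $E$, every Borel set $F$ and every $t>0$,
\begin{align}
\Per_s(E)\,|F|^N&\le C\big(\mu_E(F_t)+t^{-s}\big),\label{eq:lower}\\
\mu_E(F)&\le C\big(\Per_s(E)+t^{-s}\big)|F_t|^{1/2}.\label{eq:upper}
\end{align}
If $S\subset M$ is a smooth closed embedded hypersurface, there is a constant $C_S$, independent of $E$, such that
\begin{equation}\label{eq:tube}
C_S^{-1}\,t\le\frac{\mu_E(S_t)}{\Per_s(E)}\le C_S\,t\qquad\text{whenever }C_S\ell_E\le t\le1 .
\end{equation}
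\end{thm}

By \eqref{eq:tube}, a thin neighborhood of a hypersurface carries, up to constants, the same fraction of the energy as of the volume. This should be compared with \cite{SZ}.

We call \emph{limit measure} any weak limit of $\mu_{E^j}/\Per_s(E^j)$, where the sets $E^j$ are $s$-minimal and $\Per_s(E^j)\to\infty$. The distance from a limit measure to the uniform one can be bounded explicitly.

\begin{thm}[Almost equidistribution]\label{thm:variance}
Every limit measure has the form $\Theta\,\mathrm dV/|M|$, with $\Theta\in L^2(M)$ and $\Theta>0$ almost everywhere. Let $\mathrm{Ric}\ge-kg$ with $k\ge0$, let $\lambda_1$ be the first positive eigenvalue of $-\Delta$, and set
\[
\kappa:=\frac{s(n-1)}{n-s}\Big(1+\frac{nk}{(n-1)\lambda_1}\Big)^{1/2}.
\]
If $\kappa<1$, then
\[
\fint_M(\Theta-1)^2\dd V\le\frac{\kappa^2}{1-\kappa^2}.
\]
\end{thm}

When $\mathrm{Ric}\ge0$ we have $\kappa<1$ for all $s$, and the bound depends only on $n$ and $s$. For any metric, $\kappa=O(s)$ as $s\to0$. A diagonal argument thus gives, on every closed manifold, a sequence of $s_j$-minimal sets with $s_j\to0$ whose normalized energy measures converge to $\mathrm dV/|M|$.

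The last theorem shows how far one can go.

\begin{thm}[Sharpness]\label{thm:sphere}
Let $M$ be the round sphere $\mathbf S^n$, and let $\varrho$ be the distance to a point. There are $s$-minimal sets $E^k$ with smooth boundary and $\Per_s(E^k)\to\infty$ such that
\[
\max_{x}d(x,\partial E^k)\ge c\,\ell_{E^k}^{\frac{1-s}{n-s}},
\]
and whose normalized energy measures converge to a multiple of $(\sin\varrho)^{\frac{s(n-1)}{1-s}}\mathrm dV$.
\end{thm}

\begin{rem}
Thus the exponent in \eqref{eq:hole} and the order $O(s)$ in Theorem \ref{thm:variance} are optimal, and $\Theta$ need not be constant or bounded away from zero. As $s\to1$ these limit measures concentrate on the equator, so our constants must degenerate in the classical limit. We do not prove that, for fixed $s$, the particular sequence $(E_p)$ is exactly equidistributed. Theorem \ref{thm:sphere} shows that this cannot follow from $s$-minimality alone.
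\end{rem}

Let us describe the mechanism. A stack of $j$ parallel sheets of total width $L$ has energy of order $j^sL^{1-s}$ per unit area. For $s=1$ this does not depend on $L$, so classical sheets transmit no force across themselves. For $s<1$ they do. In general, we find that the stress tensor of an $s$-minimal set, averaged above the wavelength, has all its eigenvalues between $1-s$ and $1$ times the energy density. Since this tensor is divergence free, the energy density is a positive solution of the adjoint of a uniformly elliptic equation. Such solutions can neither concentrate nor vanish, as Bauman \cite{Bau} and Fabes and Stroock \cite{FS} discovered; see also Serre \cite{Ser} on divergence-free positive tensors. The first variation formula that we use is the one behind the monotonicity formulas of \cite{MSW,CFS2}. What is new here is the ellipticity and its consequences.

\subsection{Notations}
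The letters $C,c$ denote positive constants depending only on $(M,g)$ and $s$, unless we say otherwise, and $O(\cdot)$ has the same meaning. We write $P$ for $\Per_s(E)$ when there is no ambiguity, and we put
\[
\beta:=\frac{n-s}{1-s},\qquad\text{so that}\quad n-s-\beta=-s\beta .
\]
The radius $r_0\in(0,1]$ is smaller than half the injectivity radius. We fix a smooth nonincreasing function $\eta$ with $\eta=1$ on $(-\infty,\frac12]$ and $\eta=0$ on $[1,\infty)$, and we set $\zeta(t):=-t\eta'(t)$, which is nonnegative.

\subsection{Organization of the paper}
In Section \ref{sec:stress} we construct the stress tensor and show that it is elliptic up to a bounded error. In Section \ref{sec:doubling} we deduce a doubling inequality with the sharp exponent, which gives \eqref{eq:hole} and \eqref{eq:tube}. Section \ref{sec:RH} contains a reverse H\"older inequality and completes the proofs of Theorems \ref{thm:density}, \ref{thm:energy} and \ref{thm:variance}. In Section \ref{sec:area} we pass from energy to area and prove Theorem \ref{thm:minmax}. The examples are constructed in Section \ref{sec:sphere}.

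\section{The stress tensor of an $s$-minimal set}\label{sec:stress}

In this section $E$ is a set of finite fractional perimeter and $u:=\chi_E-\chi_{\mathcal CE}$.

\subsection{The extension}
On $M\times(0,\infty)$ we write $D=(\nabla,\partial_z)$ for the full gradient. The Caffarelli--Silvestre extension of $u$ is
\[
U(\cdot,z):=\frac{z^s}{2^s\Gamma(s/2)}\int_0^\infty (\mathrm e^{t\Delta}u)\,\mathrm e^{-z^2/4t}\frac{\mathrm dt}{t^{1+s/2}}.
\]
We use the following standard facts \cite{ST,CFS2}. The function $U$ is smooth, has trace $u$, and satisfies $|U|\le1$. There is a constant $c_s>0$ such that, with $\mathrm d\omega:=c_sz^{1-s}\mathrm dV\mathrm dz$,
\begin{equation}\label{eq:ext}
\int DU\cdot DG\dd\omega=\frac14\iint(u(x)-u(y))(v(x)-v(y))K(x,y)\dd V\dd V
\end{equation}
whenever $\int|DG|^2\mathrm d\omega<\infty$ and $G$ has trace $v$. In particular $\int|DU|^2\mathrm d\omega=\Per_s(E)$, and $U$ has the least energy among functions with trace $u$. Differentiating the formula for $U$ and using $\|\nabla\mathrm e^{t\Delta}u\|_\infty\le Ct^{-1/2}$, we also get
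\begin{equation}\label{eq:grad}
|DU(x,z)|\le C/z .
\end{equation}

We define a function and a symmetric $2$-tensor on $M$ by
\[
e:=c_s\int_0^\infty z^{1-s}|DU|^2\dd z,\qquad Q:=2c_s\int_0^\infty z^{1-s}\,\nabla U\otimes\nabla U\dd z .
\]
Then $\int_Me\dd V=\Per_s(E)$, $Q\ge0$ and $\tr Q\le2e$. The \emph{stress tensor} of $E$ is $eg-Q$.

\subsection{First variation and ellipticity}
The pointwise bound $\tr Q\le2e$ does not make the stress tensor positive. The second item below shows that on average $\tr Q=se$, which does, because $s<1$.

\begin{prop}\label{prop:stress}
Let $E$ have finite fractional perimeter.
\begin{enumerate}
\item For every smooth vector field $X$,
\[
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\Per_s(\phi_X^t(E))=\int_M\langle eg-Q,\nabla X\rangle\dd V .
\]
\item For every $\psi\in C^\infty(M)$ and every $r>0$,
\[
\Big|\int_M\psi\,(\tr Q-se)\dd V\Big|+\Big|\int_M\psi\,e\dd V-\int_M\psi\dd\mu_E\Big|\le Cr^{-s}\int_M\big(|\psi|+r|\nabla\psi|\big)\dd V .
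\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Psi_t$ be the flow of a vector field $(X(x),z\lambda(x,z))$ on $M\times[0,\infty)$, where $\lambda$ is smooth and compactly supported. By a change of variables, $J(t):=\int|D(U\circ\Psi_{-t})|^2\mathrm d\omega$ is differentiable, and
\begin{multline}\label{eq:inner}
J'(0)=\int\Big[\big(\dv X+(2-s)\lambda+z\lambda_z\big)|DU|^2-2\nabla X(\nabla U,\nabla U)\\
-2(\lambda+z\lambda_z)U_z^2-2zU_z\,\nabla\lambda\cdot\nabla U\Big]\dd\omega .
\end{multline}
By minimality of the extension, $J(t)\ge\Per_s(\phi_X^t(E))$, with equality at $t=0$. The right-hand side is a smooth function of $t$ by \cite{CFS2}, so the two derivatives at $t=0$ agree. Taking $\lambda=0$ gives (1).

Now take $X=0$ and $\lambda=\psi(x)\eta(z/r)$. Then $J'(0)=0$. Since
\[
(2-s)|DU|^2-2U_z^2=2|\nabla U|^2-s|DU|^2,
\]
formulas \eqref{eq:inner} and \eqref{eq:grad} give
\[
\Big|\int_M\psi\,(\tr Q-se)\dd V\Big|\le C\int_M|\psi|\dd V\int_{r/2}^\infty\frac{\mathrm dz}{z^{1+s}}+C\int_M|\nabla\psi|\dd V\int_0^r\frac{\mathrm dz}{z^{s}} .
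\]
This bounds the first term in (2).

For the second term, apply \eqref{eq:ext} with $G=\lambda U$, whose trace is $v=\psi u$. As $u^2=1$,
\[
(u(x)-u(y))(v(x)-v(y))=2\big(\psi(x)+\psi(y)\big)|\chi_E(x)-\chi_E(y)| .
\]
Hence
\[
\int_M\psi\dd\mu_E=\int\lambda|DU|^2\dd\omega+\int U\,D\lambda\cdot DU\dd\omega .
\]
By \eqref{eq:grad} and $|U|\le1$, the right-hand side differs from $\int\psi e\dd V$ by at most the same error as above.
\end{proof}

\subsection{Energy near and far from the hypersurface}
If a ball misses $\partial E$, then $u$ is almost everywhere constant on it. So \eqref{eq:K} gives
\begin{equation}\label{eq:far}
\mathrm d\mu_E\le C\,d(\cdot,\partial E)^{-s}\dd V .
\end{equation}
In the other direction we have the clearing-out lemma, known from \cite{MSW,CFS}. We recall its short proof. It uses the monotonicity formula \cite[Theorem 1.4]{CFS2}: if $E$ is $s$-minimal and
\[
\Phi(x,r):=r^{s-n}\int_{\{d(x,\cdot)^2+z^2<r^2\}}|DU|^2\dd\omega,
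\]
then $\mathrm e^{Cr}\Phi(x,r)$ is nondecreasing for $r\le r_0$, after decreasing $r_0$ if necessary.

\begin{lem}\label{lem:clear}
If $E$ is $s$-minimal, $x\in\partial E$ and $r\le r_0$, then $\int_{B_r(x)}e\dd V\ge cr^{n-s}$. In particular $\ell_E\le C$.
\end{lem}

\begin{proof}
Suppose that $\int_{B_r(x)}e\dd V\le\delta r^{n-s}$. By monotonicity, $\Phi(y,\tau)\le C\delta$ for all $y\in B_{r/2}(x)$ and $\tau\le r/2$. Let $a(y,\tau)$ be the mean of $u$ on $B_{\tau/2}(y)$. We have
\[
|u-U(\cdot,z)|^2\le \frac{z^s}{s}\int_0^z t^{1-s}|\partial_zU(\cdot,t)|^2\dd t .
\]
Together with the Poincar\'e inequality on $B_{\tau/2}(y)\times(\tau/4,\tau/2)$, this gives
\[
1-a(y,\tau)^2=\fint_{B_{\tau/2}(y)}|u-a(y,\tau)|^2\dd V\le C\Phi(y,\tau)\le C\delta .
\]
If $\delta$ is small, the continuous function $a$ does not vanish, so it has a constant sign. Letting $\tau\to0$, we find that $u$ is almost everywhere constant on $B_{r/2}(x)$. This contradicts $x\in\partial E$.
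\end{proof}

\section{A doubling inequality}\label{sec:doubling}

From now on $E$ is $s$-minimal, so that
\begin{equation}\label{eq:divfree}
\int_M\langle eg-Q,\nabla X\rangle\dd V=0\qquad\text{for all }X .
\end{equation}
In this section we test this identity with radial vector fields.

\subsection{Balls}
Fix $x\in M$ and let $\varrho:=d(x,\cdot)$. For $r\le r_0$ we set
\[
m_x(r):=\int_M\eta(\varrho/r)\,e\dd V,\qquad\text{so that}\quad rm_x'(r)=\int_M\zeta(\varrho/r)\,e\dd V .
\]
The monotonicity formula bounds the growth of the energy from below. The next inequality bounds it from above.

\begin{prop}\label{prop:ODE}
For $r\le r_0$ we have
\[
rm_x'(r)\le\beta\,m_x(r)+C\big(r^2m_x(r)+r^{n-s}\big).
\]
If $Q$ is a multiple of $\mathrm d\varrho\otimes\mathrm d\varrho$ on $B_{r_0}(x)$, then also
\[
rm_x'(r)\ge\beta\,m_x(r)-C\big(r^2m_x(r)+r^{n-s}\big).
\]
\end{prop}

\begin{proof}
Write $m=m_x$ and $Q_{\varrho\varrho}=Q(\nabla\varrho,\nabla\varrho)$, and evaluate $\eta,\zeta$ at $\varrho/r$. The vector field $X=\eta\,\varrho\nabla\varrho$ satisfies
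\[
\nabla X=\eta\,\big(g+O(r^2)\big)-\zeta\,\mathrm d\varrho\otimes\mathrm d\varrho .
\]
By \eqref{eq:divfree} and $|Q|\le2e$,
\[
\int_M\zeta\,(e-Q_{\varrho\varrho})\dd V=\int_M\eta\,(ne-\tr Q)\dd V+O(r^2m).
\]
Proposition \ref{prop:stress}(2), with $\psi=\eta$ and with $\psi=\zeta$, gives
\[
\int_M\eta\,(ne-\tr Q)\dd V=(n-s)m+O(r^{n-s}),\qquad \int_M\zeta\,(e-\tr Q)\dd V=(1-s)rm'+O(r^{n-s}).
\]
We conclude by using $Q_{\varrho\varrho}\le\tr Q$, which is an equality in the second case.
\end{proof}

\begin{prop}\label{prop:ball}
For all $x\in M$ and $r\le r_0$,
\begin{equation}\label{eq:ball}
r^\beta\Per_s(E)\le C\big(m_x(r)+r^{n-s}\big)\le C\big(\mu_E(B_r(x))+r^{n-s}\big).
\end{equation}
Moreover, \eqref{eq:hole} holds.
\end{prop}

\begin{proof}
By Proposition \ref{prop:ODE}, for a suitable $C$,
\[
\big(\mathrm e^{-Cr^2}r^{-\beta}m_x(r)\big)'\le Cr^{-s\beta-1}.
\]
Integrating from $r$ to $r_0$, we get
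\begin{equation}\label{eq:doubling}
m_x(r_0)\le Cr^{-\beta}\big(m_x(r)+r^{n-s}\big).
\end{equation}
If $d(x,y)\le r_0/4$, then $B_{r_0/4}(y)\subset B_{r_0/2}(x)$, so $m_y(r_0/4)\le m_x(r_0)$. Using \eqref{eq:doubling} at $y$ with $r=r_0/4$, we find $m_y(r_0)\le C(m_x(r_0)+1)$. Since $M$ is compact and connected, a chain of boundedly many points extends this inequality to all $x,y\in M$. Covering $M$ by balls of radius $r_0/2$, we obtain $P\le C(m_x(r_0)+1)$. With \eqref{eq:doubling}, this proves the first inequality in \eqref{eq:ball}. The second one follows from Proposition \ref{prop:stress}(2).

Finally, let $r:=\min(r_0,\frac12d(x,\partial E))$ and assume $r>0$. By \eqref{eq:far}, $\mu_E(B_r(x))\le Cr^{n-s}$. So $P\le Cr^{-s\beta}$, that is, $r\le C\ell_E^{1/\beta}$. As $M$ has finite diameter, $d(x,\partial E)\le Cr$, and \eqref{eq:hole} follows.
\end{proof}

\subsection{Neighborhoods of a hypersurface}

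\begin{proof}[Proof of \eqref{eq:tube}]
Here constants may also depend on $S$. Let $\varrho:=d(\cdot,S)$, and let $r_1\le r_0$ be such that $\varrho^2$ is smooth on $S_{2r_1}$. For $r\le r_1$ we put
\[
h(r):=\frac1r\int_M\eta(\varrho/r)\,(e-Q_{\varrho\varrho})\dd V,\qquad \bar h(r):=\frac1r\int_M\eta(\varrho/r)\,e\dd V .
\]
Since $0\le Q_{\varrho\varrho}\le\tr Q\le2e$, Proposition \ref{prop:stress}(2) gives
\begin{equation}\label{eq:hh}
(1-s)\bar h(r)-Cr^{-s}\le|h(r)|\le\bar h(r).
\end{equation}
The vector field $X=\eta\,\varrho\nabla\varrho$ now satisfies $\nabla X=(\eta-\zeta)\,\mathrm d\varrho\otimes\mathrm d\varrho+O(r\eta)$. Hence \eqref{eq:divfree} reads
\[
|h'(r)|\le C\bar h(r)\le C\big(|h(r)|+r^{-s}\big).
\]
As $r^{-s}$ is integrable at $0$, Gronwall's lemma shows that $|h(r)|+1$ and $|h(r_1)|+1$ are comparable. By \eqref{eq:ball} at a point of $S$, we have $cP-C\le\bar h(r_1)\le CP$. So \eqref{eq:hh} yields
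\[
cP-C\le\bar h(r)\le C(P+r^{-s}).
\]
Using Proposition \ref{prop:stress}(2) once more,
\[
\mu_E(S_r)\ge r\,(cP-Cr^{-s}),\qquad\mu_E(S_{r/2})\le Cr\,(P+r^{-s}).
\]
If $r\ge C_S\ell_E$, then $r^{-s}\le C_S^{-s}P$. This proves \eqref{eq:tube} for $t\le r_1/2$ when $C_S$ is large. The range $r_1/2\le t\le1$ follows by increasing $C_S$.
\end{proof}

\section{A reverse H\"older inequality}\label{sec:RH}

To handle arbitrary sets $F$ we regularize the energy at a scale $t$ and add a multiple of $t^{-s}$. The added constant absorbs the error in Proposition \ref{prop:stress}(2), and it has no effect on the divergence.

\subsection{A Euclidean lemma}
The following statement is a special case of the theory in \cite{Bau,FS}, with a lower order term. Our tensor satisfies a condition of Cordes type \cite{Cor}, which allows a direct proof. The last step is the argument of Coifman and Fefferman \cite{CF}. Matrices carry the Hilbert--Schmidt norm.

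\begin{lem}\label{lem:eucl}
Let $s'\in(0,1)$, $\Lambda\ge0$ and $R\in(0,1]$. Let $w>0$, $q=(q_{ij})$ and $b=(b_i)$ be smooth on the closed ball $\overline B_{R/2}\subset\mathbf R^n$, and assume
\[
\partial_iw=\partial_jq_{ij}+b_i,\qquad|q|\le s'w,\qquad|b|\le\Lambda w .
\]
Let $\mathbf C:=[-a,a]^n$ with $a=R/(20n)$. Then, for every Borel set $F\subset\mathbf C$,
\[
\Big(\fint_{\mathbf C}w^2\Big)^{1/2}\le C\fint_{\mathbf C}w,\qquad\int_Fw\ge c\,\Big(\frac{|F|}{|\mathbf C|}\Big)^N\int_{\mathbf C}w,
\]
where $C,c,N$ depend only on $n,s',\Lambda$.
\end{lem}

\begin{proof}
\emph{Step 1. Doubling.} Let $B_r(x)\subset B_{R/2}$, let $X(y)=y-x$, and let $\nu$ be the outer normal of $B_r(x)$. By the divergence theorem,
\[
r\int_{\partial B_r(x)}\big(w-q(\nu,\nu)\big)=\int_{B_r(x)}\big(nw-\tr q+b\cdot X\big).
\]
So $m(r):=\int_{B_r(x)}w$ satisfies $(1-s')rm'\le(2n+\Lambda)m$. Thus $m(r')\le(r'/r)^Cm(r)$ for $r\le r'$, as long as $B_{r'}(x)\subset B_{R/2}$.

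\emph{Step 2. The $L^2$ bound.} Consider a ball whose double lies in $B_{R/2}$, and rescale it to $B_1$. The hypotheses are preserved. Let $1\le r<r'\le2$, and let $\xi$ be a cutoff function equal to $1$ on $B_r$ and supported in $B_{r'}$, with $|\nabla\xi|\le C/(r'-r)$. Then
\[
\partial_i(\xi w)=\partial_j(\xi q_{ij})+f_i,\qquad\|f\|_{L^2}\le\frac{C}{r'-r}\|w\|_{L^2(B_{r'})} .
\]
At frequencies of length at least $L$, the Fourier transforms satisfy $|\widehat{\xi w}|\le|\widehat{\xi q}|+|\widehat f|/L$. At the other frequencies we use $|\widehat{\xi w}|\le\|w\|_{L^1(B_2)}$. By Plancherel's theorem,
\[
\|\xi w\|_{L^2}\le s'\|\xi w\|_{L^2}+\frac{C}{L(r'-r)}\|w\|_{L^2(B_{r'})}+CL^{n/2}\|w\|_{L^1(B_2)} .
\]
Taking for $L$ a large multiple of $(r'-r)^{-1}$, we get
\[
\|w\|_{L^2(B_r)}\le2^{-n}\|w\|_{L^2(B_{r'})}+C(r'-r)^{-n/2}\|w\|_{L^1(B_2)} .
\]
Iterating along the radii $2-2^{-j}$ gives $\|w\|_{L^2(B_1)}\le C\|w\|_{L^1(B_2)}$. With Step 1, it follows that
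\begin{equation}\label{eq:RH}
\Big(\fint_Iw^2\Big)^{1/2}\le C\fint_Iw\qquad\text{for every cube }I\subset\mathbf C .
\end{equation}

\emph{Step 3. The lower bound.} Write $w_I:=\fint_Iw$. Given a dyadic subcube $I$ of $\mathbf C$, consider the maximal dyadic cubes $I'\subset I$ with $w_{I'}\le\frac12w_I$, and let $G$ be their union. Then $\int_{I\setminus G}w\ge\frac12\int_Iw$. By \eqref{eq:RH} and the Cauchy--Schwarz inequality, $|G|\le(1-\delta)|I|$ for some $\delta=\delta(n,s',\Lambda)\in(0,\frac12)$. By maximality and Step 1, after decreasing $\delta$, we have $w_{I'}\ge\delta w_I$ for each of these cubes. Also $w\ge\delta w_I$ almost everywhere on $I\setminus G$.

Repeating the construction inside the cubes $I'$, we find that
\[
|\{x\in\mathbf C:\ w(x)<\delta^jw_{\mathbf C}\}|\le(1-\delta)^j|\mathbf C|\qquad\text{for all }j\ge1 .
\]
If $|F|>0$, take the least $j$ for which the right-hand side is at most $|F|/2$. Then $\int_Fw\ge\frac12\delta^jw_{\mathbf C}|F|$, and $\delta^j$ is bounded below by a constant times a fixed power of $|F|/|\mathbf C|$.
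\end{proof}

\subsection{The regularized energy}
Fix normal coordinates on a ball of radius $R$ around some point of $M$. We take $R\le r_0$ so small that $\frac12\le g\le2$ there, and that the mixed components of $Q$ satisfy
\begin{equation}\label{eq:mixed}
|(Q_i^j)|\le\frac{s'}{s}\tr Q,\qquad s':=\frac{1+s}2 .
\end{equation}
This is possible, with $R$ independent of $E$ and of the point, because $Q\ge0$ and $g$ is close to the identity. Let $\phi\ge0$ be smooth, of mass $1$ and supported in $B_{1/2}\subset\mathbf R^n$, and set $\phi_t:=t^{-n}\phi(\cdot/t)$. We keep the notations $a$ and $\mathbf C$ of Lemma \ref{lem:eucl}.

\begin{lem}\label{lem:w}
There is a constant $A$ such that, for every $t\le a$, the function
\[
w:=\phi_t*\big(e\sqrt{|g|}\big)+At^{-s}
\]
satisfies the hypotheses of Lemma \ref{lem:eucl} with $\Lambda\le C$. Moreover,
\begin{equation}\label{eq:wmu}
\phi_t*\mu_E+t^{-s}\le w\le\phi_t*\mu_E+Ct^{-s},\qquad cP\le\int_{\mathbf C}w\le C(P+t^{-s}).
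\end{equation}
\end{lem}

\begin{proof}
In coordinates, \eqref{eq:divfree} says that
\[
\partial_i\big(e\sqrt{|g|}\big)=\partial_j\big(Q_i^j\sqrt{|g|}\big)+\tilde b_i
\]
in the sense of distributions. The term $\tilde b$ comes from the Christoffel symbols, and $|\tilde b|\le Ce\sqrt{|g|}$ because $|Q|\le2e$. Set $q_{ij}:=\phi_t*(Q_i^j\sqrt{|g|})$ and $b:=\phi_t*\tilde b$. Then $\partial_iw=\partial_jq_{ij}+b_i$ and $|b|\le Cw$.

We apply Proposition \ref{prop:stress}(2) with $\psi=\phi_t(x-\cdot)$ and $r=t$. The error is at most $Ct^{-s}$. By \eqref{eq:mixed},
\[
|q|\le\frac{s'}{s}\,\phi_t*\big(\tr Q\sqrt{|g|}\big)\le s'\,\phi_t*\big(e\sqrt{|g|}\big)+Ct^{-s}\le s'w,
\]
provided that $A$ is large. The same proposition gives the pointwise bounds in \eqref{eq:wmu}, hence the upper bound on $\int_{\mathbf C}w$. Finally $\int_{\mathbf C}w\ge\mu_E(\frac12\mathbf C)+c\ge cP$, by \eqref{eq:ball}.
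\end{proof}

\subsection{Proof of Theorems \ref{thm:density}, \ref{thm:energy} and \ref{thm:variance}}
We fix finitely many charts as above, such that the cubes $\frac12\mathbf C$ cover $M$.

\begin{proof}[Proof of Theorem \ref{thm:energy}]
It remains to prove \eqref{eq:lower} and \eqref{eq:upper}. We may assume $F\ne\emptyset$ and $t\le a$. Indeed, \eqref{eq:upper} is trivial for $t\ge a$. Inequality \eqref{eq:lower} is trivial for $t>\operatorname{diam}M$, and for the intermediate values it follows from the case $t=a$.

In one of the charts, $|F\cap\mathbf C|\ge c|F|$. By Lemmas \ref{lem:eucl} and \ref{lem:w},
\[
c|F|^NP\le\int_{F\cap\mathbf C}w\le\mu_E(F_t)+Ct^{-s},
\]
which is \eqref{eq:lower}. In each chart, the same lemmas give
\begin{equation}\label{eq:L2}
\|\phi_t*\mu_E\|_{L^2(\mathbf C)}\le\|w\|_{L^2(\mathbf C)}\le C(P+t^{-s}).
\end{equation}
Since $\mu_E(F\cap\frac12\mathbf C)\le\int_{F_t\cap\mathbf C}\phi_t*\mu_E$, we obtain \eqref{eq:upper} from the Cauchy--Schwarz inequality, by summing over the charts.
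\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
We proved \eqref{eq:hole} in Proposition \ref{prop:ball}. Let $F:=\{d(\cdot,\partial E)>\lambda\ell_E\}$ and $t:=\lambda\ell_E/2$. By \eqref{eq:far}, $\mu_E(F_t)\le Ct^{-s}$. So \eqref{eq:lower} gives $|F|^N\le Ct^{-s}/P\le C\lambda^{-s}$.

Now let $t:=\ell_E/\lambda$. If $t\le r_0$, Lemma \ref{lem:clear} shows that a maximal $2t$-separated subset of $\partial E$ has at most $CPt^{s-n}$ points. Hence
\[
|\{d(\cdot,\partial E)<t\}|\le CPt^s=C\lambda^{-s}.
\]
If $t>r_0$, then $\lambda\le C$ and this bound is trivial. This proves \eqref{eq:typical}.
\end{proof}

The last computation in the next proof is that of the almost-Schur lemma of De Lellis and Topping \cite{DT}.

\begin{proof}[Proof of Theorem \ref{thm:variance}]
Let $\bar\mu$ be the limit of $\mu_{E^j}/P_j$, where $P_j=\Per_s(E^j)\to\infty$. For fixed $t$, \eqref{eq:L2} gives $\|\phi_t*\bar\mu\|_{L^2(\mathbf C)}\le C$. Letting $t\to0$, we see that $\bar\mu=\Theta\,\mathrm dV/|M|$ with $\Theta\in L^2$. If $F$ is compact, \eqref{eq:lower} gives $|F|^N\le C\bar\mu(\overline{F_t})$ for all $t>0$, so $|F|^N\le C\bar\mu(F)$. Thus $\Theta>0$ almost everywhere.

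By Proposition \ref{prop:stress}(2), the measures $e_j\,\mathrm dV/P_j$ converge to $\bar\mu$. Along a subsequence, $Q_j\,\mathrm dV/P_j$ converges to a nonnegative tensor-valued measure of trace $s\bar\mu$. We write it as $T\bar\mu$, with $T\ge0$ and $\tr T=s$. Passing to the limit in \eqref{eq:divfree},
\begin{equation}\label{eq:limit}
\int_M\Theta\,\big(\dv X-\langle T,\nabla X\rangle\big)\dd V=0 .
\end{equation}
As $\Theta\in L^2$, this extends to all $X\in W^{1,2}$.

Let $\Delta f=\Theta-1$ and take $X=\nabla f$. We denote trace-free parts by a circle, and we use the norm of $L^2(\mathrm dV/|M|)$. Then \eqref{eq:limit} becomes
\[
\Big(1-\frac sn\Big)\|\Theta-1\|^2=\fint_M\Theta\,\langle T^\circ,(\nabla^2f)^\circ\rangle\dd V .
\]
Since $T\ge0$, we have $|T^\circ|^2\le s^2\frac{n-1}n$. Bochner's formula gives
\[
\|(\nabla^2f)^\circ\|^2=\frac{n-1}n\|\Delta f\|^2-\fint_M\mathrm{Ric}(\nabla f,\nabla f)\dd V\le\Big(\frac{n-1}n+\frac k{\lambda_1}\Big)\|\Theta-1\|^2 .
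\]
Therefore $\|\Theta-1\|\le\kappa\|\Theta\|$. We conclude by using $\|\Theta\|^2=1+\|\Theta-1\|^2$.
\end{proof}

\section{From energy to area}\label{sec:area}

In this section we prove Theorem \ref{thm:minmax}. The lower bound on the area holds for all $s$-minimal sets. The upper bound uses the Morse index.

\subsection{Lower bound}
For $f\in BV(M)$, a Borel set $G$ and $\tau\in(0,1]$, we have the standard inequality
\begin{equation}\label{eq:interp}
\int_G\int_M|f(x)-f(y)|K(x,y)\dd V\dd V\le C\tau^{1-s}|\nabla f|(G_{2\tau})+C\tau^{-s}\|f\|_{L^1(M)} .
\end{equation}
To see it, we may assume $\tau\le r_0$. Pairs with $d(x,y)\ge\tau$ are controlled by \eqref{eq:K}. For the others, write $y=\exp_x(hv)$ with $|v|=1$ and $h<\tau$. As the geodesic flow preserves the Liouville measure, the integral of $|f(x)-f(\exp_x(hv))|$ over $x\in G$ and $|v|=1$ is at most $Ch|\nabla f|(G_{2\tau})$. It remains to integrate against $h^{-1-s}\mathrm dh$.

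\begin{prop}\label{prop:arealow}
Let $E$ be $s$-minimal, let $F$ be a Borel set with $|F|>0$, and let $N$ be as in Theorem \ref{thm:energy}. If $C\ell_E|F|^{-N/s}\le t\le1$, then
\[
\Per(E;F_t)\ge c\,\ell_E^{-1}|F|^{N/s}.
\]
\end{prop}

\begin{proof}
We may assume that $\Per(E;F_t)$ is finite. Apply \eqref{eq:lower} with $t/2$, and \eqref{eq:interp} with $f=\chi_E$ and $G=F_{t/2}$. For $\tau\le t/4$ this gives
\[
P|F|^N\le C_1\big(\tau^{1-s}\Per(E;F_t)+\tau^{-s}\big).
\]
Choose $\tau$ such that $2C_1\tau^{-s}=P|F|^N$. This is allowed by the assumption on $t$, and it yields $\Per(E;F_t)\ge\tau^{-1}$.
\end{proof}

\subsection{Upper bound}
We use the $BV$ estimate for almost stable solutions proved in \cite{CFS}, which goes back to Cinti, Serra and Valdinoci \cite{CSV}. We state it in scale-invariant form.

\begin{prop}[\cite{CFS}]\label{prop:BV}
There are constants $r_1,\Lambda_0,\theta\in(0,1)$ and $C$, independent of $\varepsilon$, with the following property. Let $v:M\to(-1,1)$ be a critical point of $\mathcal E_\varepsilon$, let $r\le r_1$, and assume that
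\begin{equation}\label{eq:good}
\mathcal E_\varepsilon''(v)[\xi,\xi]\ge-\Lambda_0r^{-n-s}\|\xi\|_{L^1}^2\qquad\text{for all }\xi\in C_c^1(B_r(x)).
\end{equation}
Then $\int_{B_{\theta r}(x)}|\nabla v|\dd V\le Cr^{n-1}$.
\end{prop}

In \cite{CFS}, a bound on the index is turned into \eqref{eq:good} for one ball out of a finite family. We refine this by counting the bad balls at each scale.

\begin{prop}\label{prop:areaup}
For every open set $F$, every $p\ge1$ and every $t>0$,
\[
\Per(E_p;F)\le C\big(p^{1/n}|F_t|^{1-1/n}+t^{-1}|F_t|\big).
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm:CFS} and lower semicontinuity, it is enough to prove the same bound for $\int_F|\nabla v|\dd V$, when $v:M\to(-1,1)$ is a critical point of $\mathcal E_\varepsilon$ of index at most $p$.

Let $r(x)$ be the supremum of the radii $r\le r_1$ for which \eqref{eq:good} holds, with $r(x)=0$ if there are none. Condition \eqref{eq:good} passes from a ball to any ball of smaller radius contained in it. Hence $x\mapsto r(x)$ is $1$-Lipschitz.

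\emph{Step 1. Counting bad balls.} We claim that
\begin{equation}\label{eq:weak}
|\{x:\ r(x)<\tau\}|\le Cp\,\tau^n\qquad\text{for all }\tau>0 .
\end{equation}
We may assume $\tau\le r_1$. Let $L\ge4$, and let $x_1,\dots,x_m$ be a maximal $L\tau$-separated subset of $\{r<\tau\}$. There are functions $\xi_i\in C_c^1(B_\tau(x_i))$ with $\|\xi_i\|_{L^1}=1$ and
\[
\mathcal E_\varepsilon''(v)[\xi_i,\xi_i]<-\Lambda_0\tau^{-n-s}.
\]
Their supports are disjoint. So by \eqref{eq:K}, for each $i$,
\[
\sum_{j\ne i}\big|\mathcal E''_\varepsilon(v)[\xi_i,\xi_j]\big|=\sum_{j\ne i}\Big|\iint\xi_i(x)\xi_j(y)K(x,y)\Big|\le C\sum_{j\ne i}d(x_i,x_j)^{-n-s}\le C(L\tau)^{-n-s}.
\]
Fix $L$ such that the last term is smaller than $\Lambda_0\tau^{-n-s}$. Then $\mathcal E''_\varepsilon(v)$ is negative definite on the span of the $\xi_i$, so $m\le p$. The balls $B_{L\tau}(x_i)$ cover $\{r<\tau\}$, and \eqref{eq:weak} follows.

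\emph{Step 2. Summing the local bounds.} Let $h:=\min(r,t)$. This function is $1$-Lipschitz, and it is positive almost everywhere by \eqref{eq:weak}. If $y\in F$ and $d(x,y)<\theta h(y)/4$, then $x\in F_t$, $y\in B_{\theta h(x)}(x)$, and $h(x)$ is comparable to $h(y)$. By Fubini's theorem and Proposition \ref{prop:BV},
\[
\int_F|\nabla v|\dd V\le C\int_{F_t}h(x)^{-n}\int_{B_{\theta h(x)}(x)}|\nabla v|\dd V\dd V(x)\le C\int_{F_t}\Big(\frac1r+\frac1t\Big)\dd V .
\]
Finally, \eqref{eq:weak} gives
\[
\int_{F_t}\frac{\mathrm dV}r\le\int_0^\infty\min\big(|F_t|,Cp\lambda^{-n}\big)\dd\lambda\le Cp^{1/n}|F_t|^{1-1/n}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:minmax}}
By Theorem \ref{thm:CFS}, the wavelength of $E_p$ is comparable to $p^{-1/n}$. The first item is thus \eqref{eq:hole}. The second one follows from Propositions \ref{prop:arealow} and \ref{prop:areaup} with $F=M$ and $t=1$. For the finitely many values of $p$ to which Proposition \ref{prop:arealow} does not apply, we use that $\Per(E_p)>0$.

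For the third item, let $F$ be compact and fix $t\in(0,1]$. We apply Proposition \ref{prop:arealow} to $F$ and Proposition \ref{prop:areaup} to $F_t$, divide by $\Per(E_p)$, and let $p\to\infty$ along the subsequence. This gives
\[
\sigma(\overline{F_t})\ge c|F|^{N/s},\qquad\sigma(F_t)\le C|F_{2t}|^{1-1/n}.
\]
Letting $t\to0$ proves the claim for compact sets, with $N/s$ in place of $N$. It extends to Borel sets by inner regularity.\qed

\section{Examples on the round sphere}\label{sec:sphere}

Let $o\in\mathbf S^n$ and $\varrho:=d(o,\cdot)$. The group $O(n)$ acts on $\mathbf S^n$ by isometries fixing $o$. We obtain the examples by \emph{maximizing} the fractional perimeter among sets bounded by at most $k$ parallel spheres.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
\emph{Step 1. Construction.} Consider the sets
\[
\Big\{x:\ \prod_{i=1}^k(\varrho(x)-r_i)>0\Big\},\qquad0\le r_1\le\dots\le r_k\le\pi .
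\]
Their indicator functions are bounded in $BV$, and depend continuously on $(r_i)$ in $L^1$. By \eqref{eq:interp}, applied to the difference of two of them, they also depend continuously on $(r_i)$ in $H^{s/2}$. So $\Per_s$ attains its maximum over this family, at a set $E^k$. The boundary of $E^k$ is a finite union of parallel spheres.

An $O(n)$-invariant vector field has the form $f(\varrho)\partial_\varrho$, and its flow preserves the family. So the first variation of $\Per_s$ at $E^k$ vanishes on invariant fields. By Proposition \ref{prop:stress}(1), the first variation is linear and $O(n)$-invariant. Averaging over the group, we see that it vanishes on all fields. Thus $E^k$ is $s$-minimal.

For $r_i=i\pi/k$, the indicator functions converge to $\frac12$ weakly in $L^2$, and no subsequence converges strongly. As $H^{s/2}$ embeds compactly in $L^2$, their fractional perimeters tend to infinity. Hence $\Per_s(E^k)\to\infty$.

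\emph{Step 2. The limit measure.} The extension $U$ depends only on $\varrho$ and $z$, so $Q$ is a multiple of $\mathrm d\varrho\otimes\mathrm d\varrho$. Hence, for any subsequential limit, $\Theta=\Theta(\varrho)$ and $T=s\,\mathrm d\varrho\otimes\mathrm d\varrho$ in \eqref{eq:limit}. Taking $X=f(\varrho)\partial_\varrho$ with $f\in C_c^\infty(0,\pi)$, we get
\[
\int_0^\pi\big((1-s)f'+(n-1)f\cot\varrho\big)\,\Theta\,\sin^{n-1}\!\varrho\dd\varrho=0 .
\]
So $\Theta\sin^{n-1}\varrho$ is a multiple of $(\sin\varrho)^{\frac{n-1}{1-s}}$. Since $\Theta$ has mean $1$, the limit is unique and has the stated form.

\emph{Step 3. The holes.} The second inequality of Proposition \ref{prop:ODE} applies at $o$. It gives
\[
\big(\mathrm e^{Cr^2}r^{-\beta}m_o(r)\big)'\ge-Cr^{-s\beta-1},
\]
and therefore $m_o(r)\le C(r^\beta P+r^{n-s})$ for $r\le r_0$. For $k$ large we may take $r=\ell_{E^k}^{1/\beta}$, for which $r^\beta P=r^{n-s}$. We obtain
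\[
\int_{B_{r/2}(o)}e\dd V\le Cr^{n-s}.
\]
Let $\delta>0$ be small, and suppose that $d(\cdot,\partial E^k)\le\delta r$ on $B_{r/4}(o)$. Then $B_{r/2}(o)$ contains at least $c\delta^{-n}$ disjoint balls of radius $\delta r$ centered on $\partial E^k$. By Lemma \ref{lem:clear}, the integral above is at least $c\delta^{-s}r^{n-s}$. This is impossible if $\delta$ is small enough, independently of $k$. So some point lies at distance more than $\delta\,\ell_{E^k}^{1/\beta}$ from $\partial E^k$, as claimed.
\end{proof}

\begin{thebibliography}{CFS24}

\bibitem[Bau84]{Bau} P. Bauman, \emph{Positive solutions of elliptic equations in nondivergence form and their adjoints}, Ark. Mat. \textbf{22} (1984), 153--173.

\bibitem[CRS10]{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. \textbf{63} (2010), 1111--1144.

\bibitem[CFS23]{CFS} M. Caselli, E. Florit-Simon and J. Serra, \emph{Yau's conjecture for nonlocal minimal surfaces}, arXiv:2306.07100.

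\bibitem[CFS24]{CFS2} M. Caselli, E. Florit-Simon and J. Serra, \emph{Fractional Sobolev spaces on Riemannian manifolds}, arXiv:2402.04076.

\bibitem[CSV19]{CSV} E. Cinti, J. Serra and E. Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. \textbf{112} (2019), 447--504.

\bibitem[CF74]{CF} R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. \textbf{51} (1974), 241--250.

\bibitem[Cor56]{Cor} H. O. Cordes, \emph{\"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen}, Math. Ann. \textbf{131} (1956), 278--312.

\bibitem[DT12]{DT} C. De Lellis and P. Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations \textbf{43} (2012), 347--354.

\bibitem[FS84]{FS} E. Fabes and D. Stroock, \emph{The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. \textbf{51} (1984), 997--1016.

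\bibitem[Flo24]{Flo} E. Florit-Simon, \emph{Weyl law and convergence in the classical limit for min-max nonlocal minimal surfaces}, arXiv:2406.12162.

\bibitem[IMN18]{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018), 963--972.

\bibitem[MNS19]{MNS} F. C. Marques, A. Neves and A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. \textbf{216} (2019), 421--443.

\bibitem[MSW19]{MSW} V. Millot, Y. Sire and K. Wang, \emph{Asymptotics for the fractional Allen--Cahn equation and stationary nonlocal minimal surfaces}, Arch. Ration. Mech. Anal. \textbf{231} (2019), 1129--1216.

\bibitem[Moy23]{Moy} J. Moy, \emph{$C^{1,\alpha}$ regularity of hypersurfaces of bounded nonlocal mean curvature in Riemannian manifolds}, arXiv:2303.02496.

\bibitem[Ser18]{Ser} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

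\bibitem[SZ21]{SZ} A. Song and X. Zhou, \emph{Generic scarring for minimal hypersurfaces along stable hypersurfaces}, Geom. Funct. Anal. \textbf{31} (2021), 948--980.

\bibitem[ST10]{ST} P. R. Stinga and J. L. Torrea, \emph{Extension problem and Harnack's inequality for some fractional operators}, Comm. Partial Differential Equations \textbf{35} (2010), 2092--2122.

\end{thebibliography}

\end{document}
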